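# Two particles on a chain with random contact interaction: Complete dissociation of embedded molecules at every disorder strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two particles on a chain with a contact interaction form bound pairs, some of which can lie inside the two-particle continuum. Perrin, Asbóth, Fuchs and Mosseri found numerically that disorder in the interaction makes such pairs decay. We prove that the decay is complete. For every mean interaction and every nonzero disorder, almost surely, each state with energy in the free band evolves asymptotically as two free particles. The rest of the Hilbert space is spanned by exponentially localized molecules. We also obtain a limiting absorption principle and a rate of dissociation. The same proof gives asymptotic completeness in the band for a half-space lattice with a random boundary potential, in every dimension and at every coupling. For stationary disorder, embedded surface states had previously been excluded in dimension two, at large or small disorder.

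## I. Introduction

The Hubbard model [1] is the simplest lattice description of particles that interact on contact. In one dimension it is solvable [2], and two particles can bind for either sign of the interaction. Repulsively bound pairs have been seen in optical lattices [3]. At weak interaction, some pairs have the same energy as two separate particles, and only momentum conservation keeps them from breaking up.

Perrin, Asbóth, Fuchs and Mosseri [4] removed this protection by making the interaction random in space. From numerical and perturbative evidence, they concluded that molecules localize outside the free band and dissociate inside it. They identified the long-time probability of staying bound with the spectral weight outside the band. This requires more than the instability of the clean bound states, because the disordered system might have other states in the band in which the particles travel together.

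In this article we prove that there are no such states, and we prove localization outside the band. The problem is related to three lines of work.

(1) *Surface scattering.* The pair is equivalent to one particle on a square lattice with a random potential on a line. For a half-space with a boundary potential, Jakšić and Last [5] showed that the wave operators always exist. For independent potentials with densities they proved that the spectrum in the band is purely absolutely continuous, and they obtained completeness when the potential also diverges at infinity. Absolute continuity does not exclude waves running along the surface, which do occur for periodic potentials [6]; see [7] for a general description of this obstruction. The best result we know for stationary disorder is Ref. [8]. It excludes surface states in the band in dimension two, when the disorder is large enough or small enough. Theorem 1 below has no restriction on the dimension or on the disorder strength.

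(2) *Anderson localization.* For the half-plane, Jakšić and Molchanov [9] proved that the spectrum outside the band is pure point. They obtained exponential decay of eigenfunctions at large or small coupling [10]. Theorem 2 gives exponential decay at every disorder. Its proof combines known tools: rare barriers [11], made for long-range hopping by opening a gap [12], and fractional moments [13,14]. Jiang and Shi [15] recently combined barriers with fractional moments for power-law hopping. As they do, we select the barriers through random marks that preserve conditional independence.

(3) *Random matrices.* Our main estimate bounds a smallest singular value. Its strategy, weighing the number of candidate vectors against the probability of each, comes from work such as that of Rudelson and Vershynin [16]. Here only the diagonal is random. The new steps are a phase-space volume bound based on Green's identity, and a classification of vectors with a gap in their Fourier transform.

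Section II defines the model and states the theorems. Section III treats atomic states and Sec. IV molecular states. Section V gives the consequences for overlapping bands, and Sec. VI concludes. Two appendices contain the proofs of the probabilistic estimates.

## II. The random *U* Hubbard model

On the infinite chain, the Hamiltonian of Ref. [4] acts on $\ell^2(\mathbb Z^2)$ by

$$
(H\psi)(x,y)=-\sum_\pm\big[\psi(x\pm1,y)+\psi(x,y\pm1)\big]+\delta_{xy}U_x\psi(x,x). \tag{1}
$$

We treat two geometries together. Each has a contact set $\Sigma\simeq\mathbb Z^d$.

- **Chain:** the lattice is $\mathbb Z^2$, $\Sigma$ is the diagonal, and $d=1$.
- **Half-space:** the lattice is $\mathbb Z^d\times\{0,1,\dots\}$, $\Sigma$ is its boundary layer, and $d\ge1$.

Let $H_0$ be minus the adjacency operator and $J$ the restriction to $\Sigma$. Then

$$
H=H_0+J^*UJ. \tag{2}
$$

The spectrum of $H_0$ is $[-E_0,E_0]$, with $E_0=2d+2$. We assume that the $U_x$ are independent and have densities satisfying

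$$
\rho_x(u)\le \frac{\rho}{1+u^2} \tag{3}
$$

for some finite $\rho$. This includes Gaussian and Cauchy disorder. It also includes the uniform law on $[\bar U-W,\bar U+W]$ of Ref. [4], for all $\bar U$ and all $W>0$.

On $\mathbb Z^d$, $|x|$ is the maximum norm and $\langle x\rangle=1+|x|$. The positive constants $C,c$ are nonrandom and may change from line to line.

### A. Translation-invariant interaction

A Fourier transform along $\Sigma$ splits $H_0$ into fibers labeled by $k\in[-\pi,\pi]^d$. For the half-space, each fiber is a half-line with hopping $-1$ and on-site energy $-2\sum_j\cos k_j$. For the chain, $k$ is the center-of-mass momentum, and each fiber is a line with hopping $-2\cos(k/2)$.

On the chain with $U_x\equiv\bar U>0$, each fiber has one bound state [4]. Its energy and its weight on the contact site are

$$
E_{\rm bd}(k)=\sqrt{\bar U^2+16\cos^2(k/2)},\qquad \bar U/E_{\rm bd}(k). \tag{4}
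$$

For $\bar U<4$, part of this branch lies inside $[-4,4]$. Theorem 1 is therefore false without disorder.

### B. Mapping to a dissipative operator on the contact set

Let $H_\infty$ be the restriction of $H_0$ to the complement of $\Sigma$. Let $V:\ell^2(\Sigma)\to\ell^2(\Sigma^c)$ be the hopping out of $\Sigma$. For $\operatorname{Im}z>0$, the Schur complement formula gives

$$
\begin{gathered}
G(z):=J(H-z)^{-1}J^*=K(z)^{-1},\qquad K(z)=U-\Gamma(z),\\
\Gamma(z)=z-JH_0J^*+V^*(H_\infty-z)^{-1}V .
\end{gathered} \tag{5}
$$

In momentum space, $\Gamma(z)$ is multiplication by

$$
\gamma(k,z)=
\begin{cases}
\sqrt{z-4\cos\frac k2}\,\sqrt{z+4\cos\frac k2}&\text{(chain)},\\[3pt]
\frac12\big(\omega+\sqrt{\omega-2}\,\sqrt{\omega+2}\big),\quad \omega=z+2\sum_j\cos k_j&\text{(half-space)}.
\end{cases} \tag{6}
$$

The roots are principal, and we extend them to real $z$ from above.

Fix a compact interval $I\subset(-E_0,E_0)$ and put $\mathcal R=I+i[0,1]$. For $z\in\mathcal R$, the symbol has three properties.

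- **(G1)** It is bounded and even in $k$, and $\operatorname{Im}\gamma\ge0$.
- **(G2)** It is Hölder continuous of exponent $1/2$, jointly in $z$ and in $k$ on the torus.
- **(G3)** There are $a\in(0,1)$ and $b>0$ such that, for each $z$, $\operatorname{Im}\gamma\ge b$ on some cube $|k-k_0|\le3a$.

For (G3), take $k_0=0$ for the chain and $\cos k_{0,j}=-\operatorname{Re}z/E_0$ for the half-space. Then $\operatorname{Im}\gamma(k_0,z)>0$, and compactness gives $a$ and $b$. Momenta in this cube radiate away from $\Sigma$.

### C. Atomic and molecular states

Following Ref. [4], we call the spectral subspace of $H$ for $|E|\le E_0$ the atomic subspace $\mathcal H_{\rm at}$. Its orthogonal complement is the molecular subspace $\mathcal H_{\rm mol}$.

**Theorem 1.** *In either geometry, under assumption (3), the following hold almost surely.*

*(a) The wave operators $\Omega_\pm=\operatorname{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0}$ exist, and $\operatorname{Ran}\Omega_+=\operatorname{Ran}\Omega_-=\mathcal H_{\rm at}$.*

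*(b) For every compact interval $I\subset(-E_0,E_0)$ and every $\sigma>0$,*

$$
\sup_{\operatorname{Re}z\in I,\ 0<\operatorname{Im}z\le1}\|G(z)\langle x\rangle^{-\sigma}\|<\infty. \tag{7}
$$

*(c) Let $\psi=F(H)J^*f$, with $f$ finitely supported and $F\in C_c^\infty(-E_0,E_0)$. For every $0\le\alpha<1$,*

$$
\int_{\mathbb R}(1+|t|)^\alpha\,\|Je^{-itH}\psi\|^2\,dt<\infty. \tag{8}
$$

*The quantities in (7) and (8) also have finite disorder moments of all orders.*

For the chain, $\|Je^{-itH}\psi\|^2$ is the probability that the particles are in contact, summed over all positions.

**Theorem 2.** *Let $d=1$, in either geometry, and let the $U_x$ be uniform on $[\bar U-W,\bar U+W]$ with $W>0$. Almost surely, $\mathcal H_{\rm mol}$ has an orthonormal basis of eigenfunctions of $H$ that decay exponentially in both coordinates.*

## III. Atomic states

### A. Nonradiating states are improbable

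An approximate zero mode of $K(z)$ must solve a real eigenvalue equation and must also avoid the radiating momenta. This is an overdetermined problem, and the next proposition shows that it rarely has a solution. The proof is in Appendix A.

**Proposition 1.** *There is $T_0=T_0(d,I,\rho)$ such that, for all $T\ge T_0$, $z\in\mathcal R$ and $\Lambda\subset\mathbb Z^d$ with $|\Lambda|\le e^{T^{3/2}}$,*

$$
\mathbb P\Big(\exists f\ne0 \text{ supported in }\Lambda:\ \|K(z)f\|\le e^{-3T}\|f\|\Big)\le e^{-T^{3/2}}. \tag{9}
$$

This probability is smaller than any power of the tolerance $e^{-3T}$, so we can treat all energies and scales at once. Fix $0<\sigma\le1/4$, and let $L$ range over $1,2,4,\dots$. Define $Y\in[1,\infty]$ as the least number such that

$$
\|f\|\le YL^\sigma\|K(z)f\| \tag{10}
$$

for all $L$, all $z\in\mathcal R$, and all $f$ supported in $|x|\le4L$.

We claim that all moments of $Y$ are finite. If $Y>y$, then $\|K(z)f\|<\epsilon_L\|f\|$ for some $L,z,f$, where $\epsilon_L=1/(yL^\sigma)$. By (G2), the same inequality holds with $2\epsilon_L$ at a point of a fixed grid of $C\epsilon_L^{-4}$ points in $\mathcal R$.

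Apply (9) with $e^{-3T}=2\epsilon_L$. Its hypotheses hold for large $y$, uniformly in $L$, because $(8L+1)^d\le C\epsilon_L^{-d/\sigma}$. For every $N\ge1$ we get

$$
\mathbb P(Y>y)\le C_N\sum_L\epsilon_L^N\le C_N'\,y^{-N},
$$

which proves the claim.

### B. Green function and contact time

Choose a smooth function $0\le\chi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Put $\chi_L(x)=\chi(x/L)$. By (G2), $\|[\Gamma(z),e^{ip\cdot x}]\|\le C|p|^{1/2}$. Writing $\chi$ as a Fourier integral gives

$$
\|[\Gamma(z),\chi_L]\|\le CL^{-1/2}. \tag{11}
$$

Let $f$ be supported in $|x|\le L_0$, with $L_0\ge1$. Let $g=G(z)f\in\ell^2$, where $z\in\mathcal R$ and $\operatorname{Im}z>0$. For $L\ge L_0$ we have $K\chi_Lg=f+[\chi_L,\Gamma]g$.

Apply (10) to $\chi_Lg$ and to $(\chi_{2L}-\chi_L)g$, and sum the second bound over $L,2L,4L,\dots$. This gives

$$
\begin{aligned}
\|\chi_Lg\|&\le YL^\sigma\|f\|+CYL^{\sigma-1/2}\|g\|,\\
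\|(1-\chi_L)g\|&\le CYL^{\sigma-1/2}\|g\|.
\end{aligned} \tag{12}
$$

Add the two lines and choose $L$ comparable to $\max(L_0,C'Y^4)$, with $C'$ large. The terms containing $\|g\|$ can then be absorbed, so

$$
\|G(z)f\|\le CY^2L_0^\sigma\|f\|. \tag{13}
$$

Splitting a general vector into dyadic shells yields $\|G(z)\langle x\rangle^{-2\sigma}\|\le CY^2$. Taking countably many $I$ and $\sigma$ proves (b).

Next, let $g'=G(z')f$. Then $K(z)(g-g')=(\Gamma(z)-\Gamma(z'))g'$. Apply (10) to $\chi_L(g-g')$, and bound the two tails by (12):

$$
\|g-g'\|\le CYL^\sigma\big(|z-z'|^{1/2}+L^{-1/2}\big)\big(\|g\|+\|g'\|\big).
$$

With $L$ comparable to $\max(L_0,|z-z'|^{-1})$, this becomes

$$
\|G(z)f-G(z')f\|\le C_fY^3|z-z'|^{1/2-\sigma}. \tag{14}
$$

Thus $G(E+i0)f$ exists in $\ell^2$ for every $E\in I$ and is Hölder continuous.

To prove (c), we may take $f$ real and $\operatorname{supp}F\subset I$. Stone's formula gives

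$$
Je^{-itH}F(H)J^*f=\frac1\pi\int e^{-itE}\,\Phi(E)\,dE,\qquad \Phi(E)=F(E)\operatorname{Im}\big[G(E+i0)f\big].
$$

For $0<\alpha<1$, Plancherel's theorem bounds (8) by a constant times

$$
\int\|\Phi(E)\|^2dE+\iint\frac{\|\Phi(E)-\Phi(E')\|^2}{|E-E'|^{1+\alpha}}\,dE\,dE'.
$$

By (13) and (14), this is at most $C_{f,F,\alpha}Y^6$ when $2\sigma<1-\alpha$. This proves (c) and the statement about moments.

### C. Completeness of the scattering states

The passage from finite contact time to completeness uses Kato's theory of smooth perturbations [17,18]; compare Refs. [5,8]. We use $H_\infty$ as an intermediate Hamiltonian, and extend vectors of $\ell^2(\Sigma^c)$ by zero.

*Comparison of $H_0$ and $H_\infty$.* For almost every $k$, the fibers of both operators are purely absolutely continuous. The fibers of $H_0$ and $0\oplus H_\infty$ differ by finite rank. By the Kato–Rosenblum theorem [18] and dominated convergence in $k$, each trajectory of either operator is asymptotic in norm to a trajectory of the other, as $t\to+\infty$ and as $t\to-\infty$.

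*Existence.* Diagonalize $H_\infty$ by a Fourier transform in $k$ and a sine transform, with variable $q$, on each half-line. Suppose the transform of $\phi$ is smooth and compactly supported in $(-\pi,\pi)^d\times(0,\pi)$. On that support the $q$-derivative of the energy does not vanish. Two integrations by parts give $\|V^*e^{-itH_\infty}\phi\|=O(t^{-2})$.

This is the norm of the time derivative of $e^{itH}e^{-itH_\infty}\phi$, which therefore converges. Such $\phi$ are dense, so $\Omega_\pm$ exist. Their ranges are closed, and they lie in $\mathcal H_{\rm at}$ by the intertwining relation.

*Finite contact time implies scattering.* By (5) and (6), $\|V^*(H_\infty-z)^{-1}V\|\le4$ for all nonreal $z$. Kato's theorem [17] states that such a uniform bound implies

$$
\int\|V^*e^{-itH_\infty}\phi\|^2dt\le C\|\phi\|^2 .
$$

Suppose that $\psi_t=e^{-itH}\psi$ satisfies $\int\|J\psi_t\|^2dt<\infty$. The Schrödinger equation on $\Sigma^c$ gives

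$$
\Big[e^{itH_\infty}1_{\Sigma^c}\psi_t\Big]_{t_1}^{t_2}=-i\int_{t_1}^{t_2}e^{itH_\infty}VJ\psi_t\,dt. \tag{15}
$$

Pairing with a unit vector and using Cauchy–Schwarz bounds the norm of the right side by $C(\int_{t_1}^{t_2}\|J\psi_t\|^2dt)^{1/2}$. Hence $e^{itH_\infty}1_{\Sigma^c}\psi_t$ converges as $t\to\pm\infty$. Also $\|J\psi_t\|\to0$, since it is square integrable and uniformly continuous. So $\psi_t$ is asymptotic to a trajectory of $H_\infty$, and $\psi\in\operatorname{Ran}\Omega_\pm$.

*Density.* Let $\mathcal H_\Sigma$ be the cyclic subspace of $H$ generated by $\ell^2(\Sigma)$. On its orthogonal complement $J\psi_t=0$, so $\mathcal H_\Sigma^\perp\subset\operatorname{Ran}\Omega_\pm$. In particular, $\mathcal H_{\rm mol}\subset\mathcal H_\Sigma$.

Let $\mu_x$ be the spectral measure of $J^*\delta_x$. The integral of $\mu_x$ over $U_x\in\mathbb R$ is Lebesgue measure (spectral averaging [19]). Hence, almost surely, no $\mu_x$ has an atom at $\pm E_0$. The vectors in part (c) therefore span a dense subspace of $\mathcal H_{\rm at}\cap\mathcal H_\Sigma$. They have finite contact time, so they belong to $\operatorname{Ran}\Omega_\pm$. This proves (a) and completes the proof of Theorem 1. ∎

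## IV. Molecular states

We now work under the hypotheses of Theorem 2. For real $E$ with $|E|>4$, the operator $K(E)$ is real and symmetric. For a finite interval $\Lambda$, let $G_\Lambda$ be the inverse of its restriction to $\Lambda$, which exists almost surely. Appendix B proves the following.

**Proposition 2.** *For each $|E|>4$ there are $C,\nu>0$ such that, for all finite intervals $\Lambda$ and all $x,y\in\Lambda$,*

$$
\mathbb E|G_\Lambda(x,y)|^{1/4}\le Ce^{-\nu|x-y|}. \tag{16}
$$

Fix $x$ and $E$. By Fatou's lemma, almost surely

$$
\liminf_{n\to\infty}\sum_y e^{\nu|x-y|/2}|G_{[-n,n]}(y,x)|^{1/4}<\infty .
$$

A subsequential limit gives an exponentially decaying solution of $K(E)g=\delta_x$. Extend it to $\Sigma^c$ by $-(H_\infty-E)^{-1}Vg$. The resulting vector $\Psi_E$ solves $(H-E)\Psi_E=J^*\delta_x$, and it decays exponentially by the Combes–Thomas estimate [20]. In particular, $\int(E'-E)^{-2}d\mu_x(E')<\infty$.

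By Fubini's theorem, almost surely this holds for Lebesgue-almost every $|E|>4$. Remove from these energies the countably many eigenvalues of $H$, and call the remaining set $\mathcal G$.

Now replace $U_x$ by $U_x+t$. The Simon–Wolff theorem [19] states that, under the integrability condition just obtained, the perturbed measure $\mu_x$ is pure point on $|E|>4$ for almost every $t$. By spectral averaging, its atoms there lie in $\mathcal G$ for almost every $t$.

An eigenvector $\phi$ at such an atom satisfies $(H-E)\phi=-t\,(J\phi)_x\,J^*\delta_x$. Since $H-E$ is injective, $\phi$ is a multiple of $\Psi_E$.

Because $U_x$ has a density, these conclusions hold almost surely for the original operator, simultaneously for all $x$. Since $\mathcal H_{\rm mol}\subset\mathcal H_\Sigma$, Theorem 2 follows. ∎

## V. Overlapping bands

### A. Molecular probability

Let $1_{\le R}$ project onto the sites within distance $R$ of $\Sigma$, and let $1_{>R}=1-1_{\le R}$. Write $\psi_{\rm mol}$ for the component of $\psi$ in $\mathcal H_{\rm mol}$.

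**Corollary.** *Under assumption (3), almost surely, every $\psi$ satisfies*

$$
\lim_{R\to\infty}\limsup_{|t|\to\infty}\Big|\,\|1_{\le R}e^{-itH}\psi\|^2-\|\psi_{\rm mol}\|^2\Big|=0. \tag{17}
$$

*Proof.* By Theorem 1, the atomic component is asymptotically free. Its weight within distance $R$ of $\Sigma$ tends to zero, by the Riemann–Lebesgue lemma in each fiber and dominated convergence.

For the molecular component, write

$$
(H-z)^{-1}-(H_0-z)^{-1}=-(H_0-z)^{-1}J^*\,UJ(H-z)^{-1}.
$$

The operator $UJ(H-z)^{-1}$ is bounded, and $\|1_{>R}(H_0-z)^{-1}J^*\|\to0$ as $R\to\infty$. The functions $(E-z)^{-1}$ span a dense subspace of $C_0(\mathbb R)$. Hence $\|1_{>R}(F(H)-F(H_0))\|\to0$ for every $F\in C_0(\mathbb R)$.

If $F$ vanishes on the band, then $F(H_0)=0$, so $\sup_t\|1_{>R}e^{-itH}F(H)\psi\|\to0$. Such vectors $F(H)\psi$ approximate $\psi_{\rm mol}$. ∎

For $\psi=|j,j\rangle$, Eq. (17) is the identification of the molecular probability made in Ref. [4].

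### B. Discontinuity at vanishing disorder

Take the chain with $0<\bar U<4$, and start both particles on one site. At $W=0$, all the bound states (4) survive. The long-time probability of staying bound is

$$
P(W=0)=\int_{-\pi}^{\pi}\frac{dk}{2\pi}\,\frac{\bar U}{E_{\rm bd}(k)}. \tag{18}
$$

For $W>0$, it equals $\mu_j(\{|E|>4\})$ by (17). As $W\to0$, the Hamiltonian converges in norm to the clean one, whose spectral measure has no atom at $\pm4$. Therefore

$$
\lim_{W\downarrow0}P(W)=\int_{-k_c}^{k_c}\frac{dk}{2\pi}\,\frac{\bar U}{E_{\rm bd}(k)},\qquad k_c=2\arcsin\frac{\bar U}4. \tag{19}
$$

This is strictly less than (18), so the limits of long time and weak disorder do not commute. The truncated integral appears in Ref. [4] as a spectral weight of the clean system. Equation (19) shows that it is the true survival probability at infinitesimal disorder.

## VI. Conclusion and discussion

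For the uniform random $U$ model, at every $\bar U$ and every $W>0$, each state is almost surely the sum of an asymptotically free state and a superposition of exponentially localized molecules. The two kinds of states are separated exactly at $E=\pm4$. The scattering operator $\Omega_+^*\Omega_-$ is unitary, so a collision never produces a permanently bound pair. The scattering statements also hold for a random surface in any dimension.

Several questions remain open. The proof needs a density and does not cover the Bernoulli disorder mentioned in Ref. [4]. We have not tracked the constants as $W\to0$, so we do not derive the golden-rule lifetime, and we do not claim that the range $\alpha<1$ is optimal. The level statistics of finite rings are also outside the scope of these results.

## Appendix A: Proof of Proposition 1

Fix $z$ and $\Lambda$, take $T$ large, and put $\varepsilon=e^{-T}$. All constants depend only on $d$, $I$ and $\rho$.

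For $r\le3a$, let $P_r$ project onto the momenta $|k-k_0|\le r$, with $k_0$ from (G3). Its diagonal entries equal $(r/\pi)^d$. If a bounded function $\varphi$ is a superposition of plane waves with $|k|\le a$, then, as a multiplication operator,

$$
P_r\,\varphi=P_r\,\varphi\,P_{r+a}\qquad(r\le2a). \tag{A1}
$$

### 1. Reduction to two lemmas

Write $\Gamma=A+iB$, where $A$ and $B$ have symbols $\operatorname{Re}\gamma$ and $\operatorname{Im}\gamma$. By (G1), both are real symmetric operators and $B\ge0$.

Suppose that $f$ is a unit vector supported in $\Lambda$ with $\|Kf\|\le e^{-3T}$. Then $\langle f,Bf\rangle\le e^{-3T}$. It follows that $\|Bf\|$ and $\|(U-A)f\|$ are at most $Ce^{-3T/2}$. The real and imaginary parts of $f$ obey the same bounds. One of them, call it $g$, has norm at least $2^{-1/2}$.

Put $\zeta=(1+iU)g$, so that $\|\zeta\|\ge\|g\|$. We have $\zeta=(1+iA)g+i(U-A)g$. Moreover, $A$ commutes with $P_{3a}$, and $\|P_{3a}g\|\le\|Bg\|/b$. After dividing by $\|\zeta\|$, we obtain

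$$
g\in\mathbb R^\Lambda,\qquad\|g\|\le1,\qquad\|(U-A)g\|\le\varepsilon, \tag{A2}
$$

$$
\zeta\in\mathbb C^\Lambda,\qquad\|\zeta\|=1,\qquad\|P_{3a}\zeta\|\le\varepsilon. \tag{A3}
$$

A *pattern of size $s\ge1$* is a triple $(S,w,Q)$. Here $S\subset\Lambda$ has $s$ sites, $w$ is a positive diagonal matrix on $S$, and $Q$ is a positive definite Hermitian matrix on $\mathbb C^S$ with $\|Q\|\le1/\varepsilon$. A vector $\zeta$ *fits* the pattern if

$$
|\zeta_x|\ge w_x\ \ (x\in S),\qquad\langle\zeta_S,Q\zeta_S\rangle\le1 .
$$

**Lemma 1.** *Fix a pattern. The probability that $(1+iU)g$ fits it for some $g$ satisfying (A2) is at most $C^s\det(s\,wQw)^{-1/2}$.*

**Lemma 2.** *There is a nonrandom family of patterns such that:*

1. *every $\zeta$ satisfying (A3) fits one of them;*
2. *each has $s\ge cT/\log T$ and $\det(s\,wQw)\ge e^{csT/\log T}$;*
3. *at most $e^{CsT^{1/2}\log T}$ of them have size $s$.*

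Given the lemmas, the probability in (9) is at most

$$
\sum_{s\ge cT/\log T}C^s\exp\Big(CsT^{1/2}\log T-\frac{csT}{2\log T}\Big)\le e^{-c'T^2/\log^2T}\le e^{-T^{3/2}} .
$$

This proves Proposition 1.

### 2. Probability of one pattern (Lemma 1)

Replace $A$ by its restriction to $\Lambda$, and condition on the $U_x$ with $x\notin S$. For $f\in\mathbb R^\Lambda$, define

$$
Zf=(f+iAf)|_S,\qquad q(f)=\|f\|^2+\varepsilon^{-2}\|1_{\Lambda\setminus S}(U-A)f\|^2+\langle Zf,QZf\rangle .
$$

Neither the real-linear map $Z$ nor the positive definite form $q$ depends on the remaining random variables. If $g$ satisfies (A2) and $\zeta=(1+iU)g$ fits the pattern, then

$$
\|Zg-\zeta_S\|\le\varepsilon,\qquad q(g)\le1+1+(1+\sqrt\varepsilon)^2\le6. \tag{A4}
$$

*Green's identity.* Since $A$ is symmetric,

$$
\begin{aligned}
\operatorname{Im}\langle Zf,Zf'\rangle&=\sum_{x\in S}\big[f_x(Af')_x-(Af)_xf'_x\big]\\
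&=\sum_{x\in\Lambda\setminus S}\big[f_x((U-A)f')_x-((U-A)f)_xf'_x\big].
\end{aligned}
$$

Therefore

$$
|\operatorname{Im}\langle Zf,Zf'\rangle|\le2\varepsilon\sqrt{q(f)q(f')}. \tag{A5}
$$

Choose a $q$-orthonormal basis $f_1,\dots,f_n$ of the $q$-orthogonal complement of $\ker Z$. Then $n\le2s$. Let $M$ be the complex $s\times n$ matrix with columns $Zf_j$. Every $Zf$ equals $M\xi$ for some $\xi\in\mathbb R^n$ with $\|\xi\|^2\le q(f)$.

Write $M^*M=R+iR'$, with $R$ and $R'$ real. By (A5), $\|R'\|\le2\varepsilon$. Hence $1+R/\varepsilon\le3(1+M^*M/\varepsilon)$.

By the definition of $q$, $\|Q^{1/2}M\xi\|\le\|\xi\|$ for real $\xi$. For complex $\xi$ the same holds with a factor $\sqrt2$, so $MM^*\le2Q^{-1}$. Using also $1\le Q^{-1}/\varepsilon$, we find

$$
\det(1+R/\varepsilon)\le9^s\det(1+MM^*/\varepsilon)\le\frac{27^s}{\varepsilon^s\det Q}. \tag{A6}
$$

*Upper bound on a volume.* In $\mathbb C^S\simeq\mathbb R^{2s}$, consider the ellipsoid

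$$
\mathcal E=\big\{M\xi+\sqrt\varepsilon\,\xi':\ \xi\in\mathbb R^n,\ \xi'\in\mathbb C^S,\ \|\xi\|^2+\|\xi'\|^2\le10\big\}.
$$

The Gram matrix of $M$, viewed as a real-linear map, is $R$. So (A6) gives

$$
\operatorname{vol}\mathcal E=\frac{(10\pi\varepsilon)^s}{s!}\det(1+R/\varepsilon)^{1/2}\le\Big(\frac{C\sqrt\varepsilon}{s}\Big)^s(\det Q)^{-1/2}. \tag{A7}
$$

*Lower bound on the same volume.* Put $\theta_x=\arctan U_x$. By (3), these angles are independent with densities at most $\rho$. Let $\Theta\subset(-\pi/2,\pi/2)^S$ be the set of angles for which the event of the lemma occurs. It is relatively closed, because $g$ ranges over a compact set.

For $\theta\in\Theta$, a corresponding vector has the form $\zeta_x=r_xe^{i\theta_x}$, with $r_x$ real and $|r_x|\ge w_x$. Increase each $|r_x|$ by any amount in $[0,\sqrt{\varepsilon/s}]$. By (A4), the new point is within $2\sqrt\varepsilon$ of $Zg$, and so it lies in $\mathcal E$.

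The map $(r,\theta)\mapsto(r_xe^{i\theta_x})_x$ is injective where all $r_x\ne0$, and its Jacobian is $\prod|r_x|$. Thus

$$
\operatorname{vol}\mathcal E\ge|\Theta|\,(\varepsilon/s)^{s/2}\det w .
$$

Comparing with (A7) gives $\rho^s|\Theta|\le C^s\det(s\,wQw)^{-1/2}$. The bound is uniform in the conditioned variables. ∎

### 3. Construction of the patterns (Lemma 2)

Let $\varphi(x)$ be the Fourier transform of the probability density on $(-a,a)^d$ proportional to $\prod_j\exp[-1/(a^2-k_j^2)]$. This standard bump function gives a real $\varphi$ with

$$
\varphi(0)=1,\qquad|\varphi|\le1,\qquad|\varphi(x)|\le Ce^{-c\sqrt{|x|}}.
$$

Put $\varphi_y=\varphi(\cdot-y)$, $\ell=\lceil T^4\rceil$ and $v=(2\ell+1)^d$. Let $\square_y$ be the cube of radius $\ell$ around $y$, which has $v$ sites. We assign a pattern to each $\zeta$ satisfying (A3), and take the family of all patterns so obtained.

*Step 1: centers.* Call $y\in\Lambda$ good if

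$$
|\zeta_y|\ge\tfrac12|\Lambda|^{-1/2},\qquad\|P_{2a}\varphi_y\zeta\|\le e^{-T/2}|\zeta_y| .
$$

Sites that fail the first condition contribute at most $1/4$ to $\|\zeta\|^2$. By (A1), sites that fail the second contribute at most

$$
e^T\sum_y\|\varphi_yP_{3a}\zeta\|^2\le\|\varphi\|_2^2\,e^{-T}\le\tfrac14 .
$$

Sort the good sites by their residue modulo $2\ell+1$ in each coordinate, and by the power of two $\lambda$ with $\lambda\le|\zeta_y|<2\lambda$. Since $\frac14e^{-T^{3/2}/2}\le\lambda\le1$, there are at most $vT^{3/2}$ classes. One class $X$ therefore satisfies

$$
\lambda^2|X|\ge(8vT^{3/2})^{-1}\ge v^{-2}. \tag{A8}
$$

The cubes $\square_y$, $y\in X$, are disjoint. Define $\phi=\sum_{y\in X}1_{\square_y}\varphi_y$ and $h=\phi\zeta$. Then $|\phi|\le1$, and for $y\in X$ we have $h_y=\zeta_y$ and

$$
\|P_{2a}1_{\square_y}h\|\le2\lambda e^{-T/2}+Ce^{-cT^2}\le3\lambda e^{-T/2}.
$$

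*Step 2: a threshold.* Let $S(\eta)=\{x:|h_x|\ge\lambda\eta\}$. For $0<\eta\le1$, this set contains $X$ and has at most $v|X|$ sites. Put

$$
m=\lceil\log_2v\rceil,\qquad\tau=e^{T/(8m)},\qquad\eta_j=e^{-T/8}\tau^{-j}\quad(0\le j\le m).
$$

Since $2^m\ge v$, some $j\ge1$ satisfies $|S(\eta_j)|\le2|S(\eta_{j-1})|$. Set $\eta=\eta_j$, $S=S(\eta)$, $S'=S(\tau\eta)$, $s=|S|$ and $S_y=S\cap\square_y$. Then

$$
e^{-T/4}\le\eta\le e^{-T/8},\qquad|S'|\ge s/2,\qquad\log\tau\ge cT/\log T.
$$

Removing the entries below the threshold changes $1_{\square_y}h$ by at most $\sqrt v\,\lambda\eta$ in norm. Hence

$$
\|P_{2a}1_{S_y}h\|\le2\sqrt v\,\lambda\eta. \tag{A9}
$$

*Step 3: each $S_y$ is large.* This step is an elementary form of Turán's lemma; see [21]. For each $x'\in S_y\setminus\{y\}$, choose a coordinate $i(x')$ in which $x'$ differs from $y$. Define

$$
\Xi(x)=\prod_{x'\in S_y\setminus\{y\}}\frac{\sin\big[\frac av(x-x')_{i(x')}\big]}{\sin\big[\frac av(y-x')_{i(x')}\big]} .
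$$

There are fewer than $v$ factors, so all momenta of $\Xi$ satisfy $|k|\le a$. Each denominator has modulus at least $a/(2v)$. By construction, $\Xi\,1_{S_y}h=\zeta_y\delta_y$. Equations (A1) and (A9) now give

$$
(a/\pi)^{d/2}\lambda\le\|P_a\,\Xi\,1_{S_y}h\|\le(2v/a)^{|S_y|}\,2\sqrt v\,\lambda\,e^{-T/8}.
$$

Thus $|S_y|\ge cT/\log T$, and

$$
s\ge c|X|\,T/\log T. \tag{A10}
$$

*Step 4: the pattern.* For $x\in S$, let $w_x$ be the power of two with $w_x\le|\zeta_x|<2w_x$. Then $w_x\ge\lambda\eta/2$. On $\mathbb C^S$, define

$$
\Pi=\bigoplus_{y\in X}1_{S_y}P_{2a}1_{S_y},\qquad Q=\frac1{8vs}\Big(w^{-2}+\frac{\phi\,\Pi\,\phi}{\lambda^2\eta^2}\Big).
$$

We have $0\le\Pi\le1$, and every diagonal entry of $\Pi$ equals $p=(2a/\pi)^d$. By (A9) and (A8), respectively,

$$
\langle\zeta_S,Q\zeta_S\rangle\le\frac{4s+4v|X|}{8vs}\le1,\qquad\|Q\|\le\frac{5}{8vs\lambda^2\eta^2}\le ve^{T/2}\le e^T .
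$$

So $(S,w,Q)$ is a pattern and $\zeta$ fits it. This is property 1.

Let $D=\phi w/(\lambda\eta)$. This real diagonal matrix satisfies $|D_x|\ge\tau/2$ on $S'$. Therefore

$$
\begin{aligned}
(8v)^s\det(s\,wQw)&=\det(1+D\Pi D)=\det(1+\Pi^{1/2}D^2\Pi^{1/2})\\
&\ge\det\Big(1+\frac{\tau^2}4\,\Pi^{1/2}1_{S'}\Pi^{1/2}\Big)\\
&\ge(1+\tau^2/4)^{p|S'|}\ge(\tau/2)^{ps}.
\end{aligned}
$$

In the last line we used $1+t\mu\ge(1+t)^\mu$ for $t\ge0$ and $0\le\mu\le1$. It applies to the eigenvalues of $\Pi^{1/2}1_{S'}\Pi^{1/2}$, whose sum is $p|S'|$. Since $\log v=O(\log T)$, this bound and (A10) prove property 2.

*Step 5: counting.* The pattern is determined by $(X,S,\lambda,j,w)$. Fix $s$.

- By (A10), there are at most $(|\Lambda|+1)^{Cs\log T/T}\le e^{CsT^{1/2}\log T}$ choices of $X$.
- The set $S$ lies in a union of cubes with at most $vs$ sites, which gives at most $\binom{vs}{s}\le(ev)^s$ choices.
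- Each of $\lambda$, $j$ and the $s$ numbers $w_x$ has at most $CT^{3/2}$ values.

The product of these bounds proves property 3. ∎

## Appendix B: Proof of Proposition 2

Fix $|E|>4$. By (6), $\gamma$ is real, even and analytic on the circle, and $\gamma'\ne0$ on $(0,\pi)$. In particular, $|\Gamma(x,y)|\le Ce^{-\kappa|x-y|}$ for some $\kappa>0$. In this appendix, $a$ and $b$ denote sites.

We use the a priori bound of Aizenman and Molchanov [13,20]. For independent diagonal entries with uniformly bounded densities and $0<s<1$, the average over $U_x$ and $U_y$ alone satisfies

$$
\mathbb E_{U_x,U_y}|G_\Lambda(x,y)|^s\le C_s , \tag{B1}
$$

uniformly in $\Lambda$ and in the other entries.

### 1. A potential with a gap

Choose $u_0\in(\bar U-W,\bar U+W)$ different from $\gamma(0)$, $\gamma(\pi/2)$ and $\gamma(\pi)$. If $u_0$ is outside the range of $\gamma$, put $u^*\equiv u_0$. Then $u^*-\Gamma$ is invertible.

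Otherwise $u_0=\gamma(\pm k_1)$, with $k_1\in(0,\pi)\setminus\{\pi/2\}$. Put $u^*_x=u_0+2\epsilon\cos(2k_1x)$, with $\epsilon$ small. Restricted to the momenta $\pm k_1+p$, $|p|\le\epsilon^{2/3}$, the operator $u^*-\Gamma$ consists of the blocks

$$
\begin{pmatrix}-\gamma'(k_1)p&\epsilon\\ \epsilon&\gamma'(k_1)p\end{pmatrix}+O(\epsilon^{4/3}).
$$

Their singular values are at least $\epsilon/2$. The restriction to the remaining momenta has an inverse of norm $O(\epsilon^{-2/3})$, and the coupling between the two parts has norm at most $2\epsilon$. The Schur complement correction is thus $O(\epsilon^{4/3})$, so $u^*-\Gamma$ is again invertible.

In both cases, choose $\epsilon'>0$ small, so that all intervals $[u_x^*-2\epsilon',u_x^*+2\epsilon']$ lie in the support of the disorder. A Neumann series and the Combes–Thomas argument give

$$
|(u-\Gamma)^{-1}(x,y)|\le Ce^{-c|x-y|}\qquad\text{whenever }\|u-u^*\|_\infty\le\epsilon'. \tag{B2}
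$$

### 2. Decay across one barrier

Let $\beta(L)$ be the supremum of $\mathbb E|G_\Lambda(x,y)|^{1/4}$ over finite intervals $\Lambda$ and sites with $|x-y|\ge L$. We show that $\beta(L)\to0$.

Mark a site $n$ if $|U_n-u^*_n|\le\epsilon'$, and condition on all marks. The $U_n$ remain independent with uniformly bounded densities, so (B1) still holds. Fix $\ell$. With probability tending to one as $L\to\infty$, there is a fully marked interval $\mathcal B=[m-2\ell,m+2\ell]$ strictly between $x$ and $y$. We take $x<y$ and work on this event.

Let $u=U$ on $\mathcal B$ and $u=u^*$ elsewhere. For $|a-m|\le\ell$, put $f=1_{\mathcal B}(u-\Gamma)^{-1}\delta_a$. Then

$$
Kf=\delta_a-r,\qquad r=(u-\Gamma)1_{\mathcal B^c}(u-\Gamma)^{-1}\delta_a .
$$

By (B2), $|r_b|\le Ce^{-c\ell}e^{-c|b-a|}$. Since $f$ is supported in $\Lambda$ and $f_x=0$, we have $G_\Lambda(x,a)=\sum_{b\in\Lambda}G_\Lambda(x,b)r_b$. By (B1), the conditional mean of $|G_\Lambda(x,a)|^{1/2}$ is at most $Ce^{-c\ell}$.

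With $\vartheta=1_{(-\infty,m]}$, we also have

$$
G_\Lambda(x,y)=\sum_{a,b\in\Lambda}G_\Lambda(x,a)\,[K,\vartheta](a,b)\,G_\Lambda(b,y),
$$

where $|[K,\vartheta](a,b)|\le Ce^{-\kappa|a-m|-\kappa|b-m|}$. Take the power $1/4$ term by term and apply Cauchy–Schwarz. Use the preceding bound when $|a-m|\le\ell$, and (B1) for all other factors. The conditional mean of $|G_\Lambda(x,y)|^{1/4}$ is then at most $Ce^{-c\ell}$.

When there is no marked interval, we use (B1) directly. Hence $\limsup_L\beta(L)\le Ce^{-c\ell}$ for every $\ell$, and $\beta(L)\to0$.

### 3. Exponential decay

This step follows the finite-volume method of Ref. [14]. Suppose $y>m:=x+L$. Cut $\Lambda$ between $m$ and $m+1$, and let $G_1$ and $G_2$ be the Green functions of the left and right parts. They are independent. Two resolvent expansions give

$$
\begin{aligned}
G_\Lambda(x,y)={}&\sum G_1(x,a)\Gamma(a,b)G_2(b,y)\\
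&+\sum G_1(x,a)\Gamma(a,b')G_\Lambda(b',a')\Gamma(a',b)G_2(b,y),
\end{aligned}
$$

where $a,a'\le m<b,b'$.

A ratio $\Phi$ of two affine functions of a uniform variable satisfies

$$
(\mathbb E|\Phi|^{3/4})^{1/3}\le C\,\mathbb E|\Phi|^{1/4}. \tag{B3}
$$

Indeed, normalize the numerator and denominator to have supremum one on the support. The left side is then bounded above, and the right side below, by absolute constants. By Cramer's rule, each Green function entry is such a ratio in each single $U_n$.

Take the power $1/4$ term by term. In the second sum, average first over $U_{a'}$ and $U_{b'}$, using Hölder's inequality with three equal exponents. Bound the middle Green function by (B1) and the outer two by (B3). This gives

$$
\mathbb E|G_\Lambda(x,y)|^{1/4}\le C\sum_{a\le m}e^{-\kappa(m-a)/4}\,\mathbb E|G_1(x,a)|^{1/4}\ \sum_{b>m}e^{-\kappa(b-m)/4}\,\mathbb E|G_2(b,y)|^{1/4}.
$$

The sum over $a$ is at most $\epsilon_L=C[\beta(L/2)+e^{-\kappa L/8}]$, which tends to zero.

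Put $\nu=\min(1/L,\kappa/8)$. Let $\mathcal M_n$ be the supremum of $e^{\nu|x-y|}\,\mathbb E|G_\Lambda(x,y)|^{1/4}$ over intervals with at most $n$ sites. It is finite by (B1). For $|x-y|\le L$ we use (B1). Otherwise we use the last inequality together with $|x-y|\le L+(b-m)+|b-y|$. The result is

$$
\mathcal M_n\le C+C\epsilon_L\mathcal M_n ,
$$

with $C$ independent of $L$ and $n$. Choosing $L$ so that $C\epsilon_L\le1/2$ bounds $\mathcal M_n$ uniformly in $n$, which is (16). ∎
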